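\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}[section]

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\length}{\mathrm{length}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\imb}{\mathrm{imb}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A near-linear time approximation scheme for Euclidean capacitated vehicle routing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Capacitated vehicle routing asks for the shortest way to serve $n$ customers by round trips from a depot, with at most $k$ customers per trip. We give a randomized $(1+\epsilon)$-approximation for the Euclidean plane that runs in time $f(\epsilon)\,n\log n$ for every $k$. In any fixed dimension $d\ge3$ the same scheme runs in time $\exp(O((\log n)^{(d-1)/2}))$ for fixed $\epsilon$, which is polynomial in three dimensions.
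\end{abstract}

\section{Introduction}

Vehicle routing goes back to Dantzig and Ramser~\cite{dr}. It differs from the traveling salesman problem (TSP) in that the vehicle has a limited load and must keep returning to its depot. Euclidean TSP has had an approximation scheme with running time $O(n\log n)$ since 1998~\cite{rs}. We show that in the plane the same running time is possible when the load is limited.

\smallskip\noindent
{\bf The capacitated vehicle routing problem.} An instance of CVRP consists of a depot and $n$ customers in $\R^d$, and an integer $k$. A solution is a set of closed tours through the depot such that every customer is served and no tour serves more than $k$ customers. The least total length of a solution is denoted $\opt$.

\smallskip\noindent
{\bf Previous work.} Haimovich and Rinnooy Kan~\cite{hr} and Asano et al.~\cite{aktt} gave polynomial time approximation schemes (PTAS) in the plane for restricted values of $k$. The first scheme for all $k$ is due to Das and Mathieu~\cite{dm} and takes time $n^{\log^{O(1/\epsilon)}n}$. Adamaszek, Czumaj and Lingas~\cite{acl} derived from it a PTAS for $k\le2^{\log^{c(\epsilon)}n}$. Jayaprakash and Salavatipour~\cite{js} reduced the time to $n^{O(\log^6n/\epsilon^5)}$, and obtained time $\exp((\log n)^{D+O(1)})$ in doubling dimension $D$. Sitters~\cite{sitters} reached $n^{f(\epsilon)\log\log n}$ in the plane.

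Most recently, Friggstad, Grandoni, Mousavi, Ren and Salavatipour~\cite{fgmrs} announced a PTAS for Euclidean CVRP. The text of that preprint was not available to us, so we cannot quote its exact running time or the dimensions it covers. We do not use it, and we claim no priority for the existence of a PTAS in any dimension that it treats.

\smallskip\noindent
{\bf Our result.} In the plane we obtain an \emph{efficient} scheme, in which the exponent of $n$ does not depend on $\epsilon$, and its running time is near-linear. Arithmetic operations on reals, including floors, roots and logarithms, count as one step.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $d\ge2$ and $\epsilon>0$. For every capacity $k$, Algorithm~\ref{alg:main} returns a feasible solution to CVRP in $\R^d$ of expected length $(1+O(\epsilon))\opt$. Its running time is at most
\[
f(\epsilon)\,n\log n\quad\text{if }d=2,\qquad\qquad
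\exp\big(f(\epsilon,d)\,(\log n)^{(d-1)/2}\big)\quad\text{if }d\ge3 .
\]
In particular it is a PTAS in $\R^3$. It can be derandomized at the price of a further factor $f(\epsilon,d)\,n^{2d+1}$ in the running time.
\end{theorem}

The function $f$ is very large. The theorem falls short of near-linear time in every fixed dimension: our exponent depends on $\epsilon$ for $d=3$, and our bound is superpolynomial for $d\ge4$.

\smallskip\noindent
{\bf Where previous approaches fail.} The schemes of \cite{dm,sitters} use Arora's randomized dissection~\cite{arora} and move every crossing of a cell boundary to a portal. If the portals of a cell of side $s$ are $s/B$ apart, each of the $\Theta(\log n)$ levels loses a fraction of order $1/B$. Hence $B$ has order $(\log n)/\epsilon$. With many tours all the portals may be in use. Even one bit per portal then gives tables of size $n^{\Theta(1/\epsilon)}$ in the plane and $\exp(\Omega(\log^2n))$ in $\R^3$.

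\smallskip\noindent
{\bf Overview of our approach.} We \emph{predict} the fine pattern of crossings from the input. First we compute weights on the customers from an approximate salesman tour. We show that a solution can be shortcut until its length has bounded density with respect to these weights. The net displacement of the solution in a cell, divided by the weight of the cell, is then a bounded vector, which we call the velocity. Where the velocity is nearly constant, it determines the net crossing pattern, given the weights.

Down the dissection the velocities form a martingale, apart from a summable error. So the \emph{squares} of their increments have bounded sum over all levels together. The dynamic program records the velocity near the boundary of a cell at resolution $s/B$, and loses about $1/B$ times one increment. By the Cauchy--Schwarz inequality the total loss is $(\sum B^{-2})^{1/2}$, where portals lose $\sum B^{-1}$. We may therefore take $B=O(\sqrt{\log n})$. We may also take $B=O(\ell^{2/3})$ for cells of height $\ell$, and in the plane this gives near-linear time because high cells are rare.

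Section~\ref{sec:alg} describes the scheme and derives Theorem~\ref{thm:main} from its components. Section~\ref{sec:dp} gives the dynamic program, Section~\ref{sec:structure} proves the Structure Theorem, Section~\ref{sec:lists} analyzes the prediction, and Section~\ref{sec:derand} removes the randomness. The appendices contain the remaining proofs.

\smallskip\noindent
{\bf Related work.} Splitting the instance into rings comes from \cite{acl}. It is also used in the PTAS for trees~\cite{mz}, and we use the form in \cite{sitters}. Grouping tours into types and keeping only total loads is the idea of Sitters~\cite{sitters}, and our covers are a variant of his general $m$-paths problem. His reduction enumerates exact loads, whereas ours has to work with approximate ones. The dissection and patching follow \cite{arora}; see also \cite{mitchell}. Summing squared deviations over scales is familiar from Jones's analytic traveling salesman theorem~\cite{jones}, and our allocation of bits to scales is the usual one in metric entropy bounds~\cite{bs}.

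\section{The Algorithm}\label{sec:alg}

We assume that $\epsilon$ is small in terms of $d$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $d$. Those in $O_\epsilon(\cdot)$ may also depend on $\epsilon$. Logarithms written $\log$ are binary.

\begin{algorithm}[htbp]\caption{Approximation scheme for CVRP}\label{alg:main}
\begin{algorithmic}[1]
\ST{}ATE Split the customers into rings (Section~\ref{sec:covers}). Do the following for each ring.
\STATE Form the types and colors. Compute the weights and the random dissection (Section~\ref{sec:pre}).
\STATE Build the lists of Theorem~\ref{thm:lists} and run the dynamic program of Section~\ref{sec:dp}.
\STATE Take the cheapest admissible plan found, and turn it into a cover (Lemma~\ref{lem:realize}).
\STATE Turn the cover into feasible tours (Lemma~\ref{lem:assemble}) and output them.
\end{algorithmic}
\end{algorithm}

\subsection{From tours to covers}\label{sec:covers}

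Put the depot at the origin; customers located there cost nothing and are set aside. Choose $\beta$ uniformly in $[0,1)$ and group the customers $y$ into \emph{rings} by the value of $\lfloor\beta+\epsilon\ln\|y\|\rfloor$. From now on $X$ is one ring and $n=|X|$. Scale it so that $1\le\|y\|\le A:=e^{1/\epsilon}$ on $X$.

A uniformly shifted grid of side $\epsilon$ partitions $X$ into \emph{zones}. The \emph{hub} of a customer is a nearest point of $\epsilon^2\mathbb Z^d$. A \emph{type} is a nonempty sequence of at most $t:=\lceil A/\epsilon^2\rceil$ triples $(Z,a,a')$, where $Z$ is a zone and $a,a'$ are hubs of customers in $Z$. A \emph{color} $c$ is a type together with a position in it, and $(Z_c,a_c,a'_c)$ is the triple in that position. The number of colors has an upper bound $q$ that depends only on $\epsilon$ and $d$. Fix a power of two $\delta$ with $\delta qtA\le\epsilon$, and let
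\[
\mathcal N=\{0\}\cup\{\lfloor(1+\delta)^j\rfloor: j\ge0,\ (1+\delta)^j\le2n\}.
\]

\begin{definition}[Covers]
A \emph{cover} $S$ consists of a number $m_\tau\in\mathcal N$ for each type $\tau$ and, for each color $c$ of $\tau$, of $m_c:=m_\tau$ directed paths from $a_c$ to $a'_c$ whose inner vertices are customers of $Z_c$. Every customer is visited exactly once. The \emph{load} $n_c$ is the number of customers of color $c$.

Chaining the paths of each type $\tau$ in order, from the depot and back to it, gives $m_\tau$ tours. Their total length over all types is $\cost(S)$. It equals the length of the paths plus a \emph{chaining cost} that depends only on the numbers $m_\tau$.

The cover is \emph{admissible} if there are integers $f_c$ with $|f_c|\le\delta n_c$ such that
\begin{equation}\label{eq:adm}
\sum_{c:\,Z_c=Z}f_c=0\ \text{ for each zone }Z,\qquad
\sum_{c\text{ of }\tau}(n_c+f_c)\le km_\tau\ \text{ for each type }\tau .
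\end{equation}
\end{definition}

Admissibility depends only on the numbers $m_\tau$ and $n_c$, and testing it is a flow problem of constant size. Every hub is at distance at least $1/2$ from the depot, so $\sum_\tau m_\tau\le\cost(S)$. The next two lemmas are proved in Appendix~\ref{app:covers}.

\begin{lemma}\label{lem:cover}
Each ring has a cover that satisfies \eqref{eq:adm} with $f=0$, such that the expected sum of their costs, in the original scale, is $(1+O(\epsilon))\opt$.
\end{lemma}

\begin{lemma}\label{lem:assemble}
An admissible cover $S$ can be turned in time $O_\epsilon(n\log n)$ into a feasible solution for $X$ of length $(1+O(\epsilon))\cost(S)$.
\end{lemma}

\subsection{Preprocessing}\label{sec:pre}

\noindent{\bf Perturbation.} Let $\Delta$ be the power of two in $[n/\delta,2n/\delta)$. Map $[-2A,2A)^d$ onto $[0,\Delta)^d$ and round the customers down to integer points. The cost of any cover changes by $O(n)=O(\delta\Delta)$, which is a fraction $O(\epsilon)$ of it. We work with the rounded instance. For a cover $S$ put $W=\cost(S)+\Delta\sum_cm_c$. Then $W=O(tA)\,\cost(S)$, so
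\begin{equation}\label{eq:W}
q\delta W=O(\epsilon)\,\cost(S).
\end{equation}

\smallskip\noindent
{\bf Weights.} Let $H$ be a salesman tour of $X$ within a constant factor of the shortest. An approximate minimum spanning tree gives one in time $O(n\log n)$~\cite{ck}. Joining the paths of a cover end to end shows that $\length(H)=O(W)$. Let $H_j(y)$ be the total length of the edges of $H$ within $2^j$ steps of $y$, in either direction. The \emph{weight} $\mu(y)$ is the least power of two with
\[
\mu(y)\ \ge\ \delta\Big(\frac\Delta n+\sum_{j\ge0}4^{-j}H_j(y)\Big).
\]
Prefix sums give all the weights in time $O(n\log n)$. The weight of a set is the sum of the weights of its members.

\smallskip\noindent
{\bf Randomized dissection.} Choose $\xi$ uniformly in $\{0,\dots,\Delta-1\}^d$. For each power of two $s\le2\Delta$, the \emph{cubes of side $s$} are the sets $-\xi+sz+[0,s)^d$ with $z\in\mathbb Z^d$. The hyperplanes that bound them are the \emph{$s$-walls}. For $s\geq1$ they are determined by $\xi\bmod s$. For a fixed point $y$, powers of two $1\le h\le s$ and any $r\ge h$,
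\begin{equation}\label{eq:wall}
\Pr[\,y\text{ is within distance $r$ of an $s$-wall}\mid\xi\bmod h\,]=O(r/s).
\end{equation}

A customer is ignored by cubes that are smaller than its weight. Precisely, for a cube $Q$ of side $s_Q$ let
\[
X_Q=\{y\in X\cap Q:\mu(y)\le s_Q\}.
\]
We call $Q$ a \emph{cell} if $X_Q\ne\emptyset$. The cells form a tree whose root has side $2\Delta$. A customer $y$ is \emph{attached} to the cell $Q(y)$ of side $\mu(y)$ that contains it. The \emph{height} of $Q$ is $\ell_Q=\max_{y\in X_Q}\log(s_Q/\mu(y))$, and $z_Q$ is the lowest corner of $Q$. Appendix~\ref{app:tools} proves the following facts.

\begin{lemma}\label{lem:weights}
(a) $1\le\mu(y)\le\Delta$ for all $y$, and $\delta\Delta\le\mu(X)=O(\delta W)$.

(b) If $y,y'$ are neighbors on $H$, then $\mu(y')\le4\mu(y)$ and $\|y-y'\|\le\mu(y)/\delta$.

(c) There are $O_\epsilon((\ell+1)2^{-\ell/2}n)$ cells of height $\ell$.
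\end{lemma}

\smallskip\noindent
{\bf Resolution.} Let $b_0\ge\log(1/\delta)$ be an integer, sufficiently large in terms of $\delta$ and $d$. Put
\[
b(\ell)=b_0+\tfrac23\log(\ell+2)\ \text{ if }d=2,\qquad
b(\ell)=b_0+\tfrac12\log\log(4\Delta)\ \text{ if }d\ge3 .
\]
In both cases
\begin{equation}\label{eq:b}
0\le b(\ell+1)-b(\ell)\le\tfrac12,\qquad\sum_{\ell=0}^{\log(2\Delta)}4^{-b(\ell)}=O(4^{-b_0}).
\end{equation}
Let $b_Q=\lceil b(\ell_Q)\rceil$, and let $\Gamma_Q$ be the grid of spacing $4^{-b_Q}s_Q$ in the closure of $Q$. If $Q$ is the cell of side $2^\ell\mu(y)$ that contains $y$, then $b_Q\ge b(\ell)$ for every shift.

For an edge $e$ between customers $x,x'$ put $w(e)=\|x-x'\|+\mu(x)+\mu(x')$. For an edge with a hub as an end put $w(e)=4\Delta$. An edge is \emph{inside} $Q$ if both ends are in $X_Q$, and is \emph{cut} by $Q$ if exactly one is. Hubs never count as members of $X_Q$. If $w(e)\le s$, a cell of side $s$ can cut $e$ only if $e$ meets an $s$-wall, which has probability $O(w(e)/s)$. Let $\cut_G(Q)$ count the edges of a fixed set $G$ that $Q$ cuts. Summing over the cells that contain each end, and using \eqref{eq:b}, gives
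\begin{equation}\label{eq:cut}
\Ex\sum_Q4^{-b_Q}s_Q\,\cut_G(Q)=O(4^{-b_0}w(G)).
\end{equation}

\subsection{The Structure Theorem}\label{sec:plans}

The \emph{imbalance} of an arc $(x,x')$ is $\one_{x'}-\one_x$, where $\one_x$ is the unit mass at $x$. We extend it linearly to sets of arcs and to fractional flows, and denote it by $\imb$. For a finitely supported signed measure $\rho$ of total mass zero, $\|\rho\|_{\tr}$ is the least length of a fractional flow with imbalance $\rho$. This is a norm. By linear programming duality it equals the maximum of $\rho(\phi):=\sum_x\rho(x)\phi(x)$ over all $1$-Lipschitz functions $\phi$.

\begin{definition}[Supported paths]\label{def:supported}
Let $E$ be the arc set of $m_c$ paths from $a_c$ to $a'_c$ that together visit each customer at most once. An arc is \emph{inner} if both its ends are customers. We call $E$ \emph{supported} if every inner arc $e=(x,x')$ has a radius $r_e\ge w(e)$ and a probability distribution $\pi_e$ on $X$ such that
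\begin{enumerate}
\item $\pi_e(y)>0$ only if $\mu(y)\le r_e$ and $\|y-x\|\le r_e$;
\item $\sum_er_e\pi_e(y)\le M\mu(y)$ for every $y\in X$, where $M:=6\delta^{-4}$.
\end{enumerate}
We write $\rho_Q$ for the imbalance of the arcs of $E$ that are inside $Q$.
\end{definition}

The measure $\rho_Q$ is the net crossing pattern of the overview. The next theorem, proved in Section~\ref{sec:lists}, is the core of the paper.

\begin{theorem}[Short lists]\label{thm:lists}
Each cell $Q$ has a list $\mathcal L_Q$ of signed measures on $\Gamma_Q$ of total mass zero, with $0\in\mathcal L_Q$, such that the following holds. After $O_\epsilon(n\log n)$ preprocessing, $\mathcal L_Q$ can be written down in time $\exp(O_\epsilon(2^{(d-1)b_Q}))$. For every supported $E$ that does not depend on $\xi$, the errors $\err(Q)=\min_{\hat\rho\in\mathcal L_Q}\|\rho_Q-\hat\rho\|_{\tr}$ satisfy
\[
\Ex\sum_Q\err(Q)=O\big(b_02^{-b_0}(M\mu(X)+m_c\Delta)\big).
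\]
\end{theorem}

We now define the objects over which the dynamic program optimizes. Add a node $\top$ above the root, with no attached customers. A \emph{node} is a cell or $\top$.

\begin{definition}[Plans]\label{def:plan}
A \emph{plan} chooses numbers $m_\tau\in\mathcal N$ and gives each customer a color of its zone. For each color $c$ and each node $Q$ it also chooses the following.
\begin{enumerate}
\item A measure $\hat\rho_Q$. For a cell it belongs to $\mathcal L_Q$, and $\hat\rho_\top=m_c(\one_{a'_c}-\one_{a_c})$.
\item A set of \emph{ports}. For a cell these are at most $(4/\delta)^d$ points of $\Gamma_Q$. The ports of $\top$ are $a_c$ and $a'_c$ if $m_c>0$, and there are none if $m_c=0$. The \emph{terminals} of $Q$ are its ports, the ports of its children and, for a cell, $z_Q$.
\item A multiset $\mathcal A_Q$ of arcs between terminals, with each arc used at most twice.
\end{enumerate}
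Going up the tree, join two terminals of $Q$ if they are the ends of an arc of $\mathcal A_Q$ or lie in one class of a child. The \emph{classes} of $Q$ are the sets of its ports that are connected to each other in this graph. We require that every port of a child is connected in this graph to a port of $Q$. We require the same of $z_Q$ if a customer of color $c$ is attached to $Q$.

The \emph{cost} of the plan is the chaining cost, plus $2\sum_y\|y-z_{Q(y)}\|$, plus the sum over all colors and nodes of
\begin{equation}\label{eq:local}
\length(\mathcal A_Q)+\Big\|\hat\rho_Q-\sum_{Q'\text{ child of }Q}\hat\rho_{Q'}-\imb(\mathcal A_Q)\Big\|_{\tr}.
\end{equation}
Loads and admissibility are defined as for covers.
\end{definition}

\begin{theorem}[Structure Theorem]\label{thm:structure}
Fix a cover $S$. For every shift $\xi$ there is a plan with the same numbers $m_\tau$ and the same coloring as $S$, such that the expected cost of these plans is $(1+O(\epsilon))\cost(S)$.
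\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $T(n)$ be the time bound in Theorem~\ref{thm:main}. Section~\ref{sec:dp} proves the next two lemmas.

\begin{lemma}[Dynamic program]\label{lem:dp}
In time $T(n)$ one can compute a family of plans, stored implicitly with their costs, loads and numbers $m_\tau$, that has the following property. For every plan, with loads $n^*_c$, some member of the family has the same numbers $m_\tau$, no greater cost, and loads $n_c$ with $|n^*_c-n_c|\le\delta n_c$.
\end{lemma}

\begin{lemma}\label{lem:realize}
In time $T(n)$ a plan can be turned into a cover with the same numbers $m_\tau$, the same loads and no greater cost.
\end{lemma}

For each ring, apply Theorem~\ref{thm:structure} to the cover $S$ of Lemma~\ref{lem:cover}, and Lemma~\ref{lem:dp} to the resulting plan. The member of the family so obtained is admissible, because $f_c=n^*_c-n_c$ satisfies \eqref{eq:adm}. So the algorithm always finds an admissible plan, and the cheapest one has expected cost $(1+O(\epsilon))\cost(S)$. Lemmas~\ref{lem:realize} and~\ref{lem:assemble} and the undoing of the perturbation lose another factor $1+O(\epsilon)$. Summing over the rings gives the bound on the length. The rings are found by sorting and their sizes add up to at most the number of customers, which gives the bound on the time. Section~\ref{sec:derand} treats the deterministic version. \qed

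\section{The Dynamic Program}\label{sec:dp}

\noindent{\bf The table.} A \emph{partial plan} for a cell $Q$ colors $X_Q$ and makes the choices of Definition~\ref{def:plan} in the subtree of $Q$. Its \emph{key} lists, for each color $c$, the measure $\hat\rho_Q$, the ports and classes of $Q$, and the value $\lfloor4^{b_Q}\ln n_c\rfloor$. Here $n_c$ is the load within $X_Q$, and a zero load has a value of its own. For each key we keep the cheapest partial plan that we generate. We store its cost, its exact loads, its choices at $Q$, and pointers to the entries used for the children.

\smallskip\noindent
{\bf Computing the table entries.} We work from the leaves up. At a cell $Q$ we try every combination of one entry for each child and of a measure, ports and arcs for each color. We discard combinations that violate the connectivity requirement. Each term \eqref{eq:local} is a transportation problem on $2^{O(b_Q)}$ points.

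The customers of one zone that are attached to $Q$ are interchangeable, so only the number that receives each color matters. We try all the splits in which every number but one is zero or has the form $\lceil(1+\delta/4q)^j\rceil$. Any split can be brought to this form by rounding down all its numbers but the largest. This changes each number by a factor of at most $e^{\delta/4}$.

At $\top$ we try all the numbers $m_\tau\in\mathcal N$, all entries of the root and all sets of arcs. The valid results form the family.

\smallskip\noindent
{\bf Analysis of the dynamic program.} Fix a plan. Define $\chi_Q=4^{-b_Q}+\max(\delta/4,\max_{Q'}\chi_{Q'})$, where $Q'$ ranges over the children of $Q$. We claim that the table of $Q$ has an entry with the measures, ports and classes of the plan, with no greater cost in the subtree, and with loads within a factor $e^{\chi_Q}$ of those of the plan in $X_Q$.

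Indeed, take such entries for the children, the choices of the plan at $Q$, and the rounded splits. This combination is valid, since rounding does not change which numbers are zero. The entry stored under its key costs no more, and its loads differ by a further factor of at most $\exp(4^{-b_Q})$. This proves the claim. The sets $X_Q$ along a downward path have a customer in common, so \eqref{eq:b} gives $\chi_Q\le\delta/4+O(4^{-b_0})\le\delta/2$. The family therefore has the property in Lemma~\ref{lem:dp}.

Neither $b_Q$ nor $|X_Q|$ increases from a cell to its children. Hence the time spent at $Q$ is
\[
\exp\big(O_\epsilon(2^{(d-1)b_Q})\big)\cdot(\log(2|X_Q|))^{O_\epsilon(1)}
\ \le\ \exp\big(O_\epsilon(2^{(d-1)b_Q})\big)+O_\epsilon(|X_Q|),
\]
where we used $xy\le x^2+y^2$. The time at $\top$ obeys the bound for the root. We have $\sum_Q|X_Q|=O_\epsilon(n\log n)$, and this also bounds the time to build the tree. For $d\ge3$ we have $2^{b_Q}=O_\epsilon(\sqrt{\log n})$, which gives $T(n)$. For $d=2$, Lemma~\ref{lem:weights}(c) gives
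\begin{equation}\label{eq:linear}
\sum_Q\exp(O_\epsilon(2^{b_Q}))\le O_\epsilon(n)\sum_{\ell\ge0}(\ell+1)2^{-\ell/2}\exp\big(O_\epsilon((\ell+2)^{2/3})\big)=O_\epsilon(n).
\end{equation}
This proves Lemma~\ref{lem:dp}.

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
Fix a color. Take all the arcs in the sets $\mathcal A_Q$, and join each customer $y$ of this color to $z_{Q(y)}$ by two opposite arcs. By induction, each such customer in $X_Q$ is connected to a port of $Q$. So there are no such customers if $m_c=0$, and otherwise each is connected to a hub.

Add an optimal flow for each norm in \eqref{eq:local}. The total imbalance telescopes to $m_c(\one_{a'_c}-\one_{a_c})$, so the sum of the added flows has integral imbalance. A fractional flow on $N$ arcs with integral imbalance can be rounded in time $O(N\log N)$ to an integral flow with the same imbalance and no greater cost~\cite{kp}. For $d=2$ we have $N=O_\epsilon(n)$ by \eqref{eq:linear}.

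After rounding, add $m_c$ return arcs $(a'_c,a_c)$. The component of $a_c$ is Eulerian and contains all the customers of the color. Removing the return arcs from an Euler tour leaves $m_c$ walks from $a_c$ to $a'_c$, which we shortcut to paths.

To keep the Euler tour short, we first cancel the directed cycles of the rounded flow, in time $O(N\log N)$~\cite{st}. Its imbalance has total variation $O_\epsilon(n)$, so it is now a union of $O_\epsilon(n)$ paths, and we replace each of them by one arc. Their ends are found by passing the units of flow through the vertices in topological order, with one split and one join of balanced trees per arc. This also takes time $O_\epsilon((N+n)\log(N+n))$. Connectivity did not rely on the added flows, so it is not affected.
\end{proof}

\section{Proof of the Structure Theorem}\label{sec:structure}

We treat each color separately. By \eqref{eq:W} we may lose $O(\delta W)$ on each. A color with $m_c=0$ gets zero measures, no ports and no arcs. So fix a color with $m_c>0$. Its arcs in $S$ have total $w$-weight $O(W)$. A \emph{link} is an undirected edge between two customers of any colors. It will be paid for twice, as a pair of opposite arcs, and so has no imbalance.

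\subsection{Making the paths supported}

\begin{lemma}\label{lem:thin}
The paths of color $c$ can be shortcut to a supported arc set $E$, and a set $\Lambda$ of links of length $O(\delta W)$ can be added, so that $G=E\cup\Lambda$ is connected and contains every customer of color $c$. Moreover $w(G)=O(W)$, customers have degree at most $6$ in $G$, and $G$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
For an inner arc $e$ of the paths and an end $x$ of $e$, let $I(e,x)$ be the longest run of consecutive customers of $H$ that starts at $x$ and has weight at most $w(e)$. It contains $x$. By Lemma~\ref{lem:weights}(b), it lies within distance $w(e)/\delta$ of $x$, and it has weight at least $w(e)/5$ unless it is all of $X$. Since $w(e)=O(\Delta)$ and $\mu(X)\ge\delta\Delta$, in both cases
\begin{equation}\label{eq:run}
\mu(I(e,x))=\Omega(\delta w(e)).
\end{equation}

Give each $y\in X$ a budget of $\mu(y)/\delta^2$. In turn, each inner arc $e$ draws from the budgets in its two runs until it has collected $w(e)$ or they are all exhausted. Call $e$ \emph{funded} if it collects $w(e)$. The set $U$ of customers whose budget is exhausted at the end has $\mu(U)=O(\delta^2W)$.

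Put into $\Lambda$ the edges of $H$ with both ends in $U$. They have length at most $\mu(U)/\delta$, and they connect each maximal run of $U$. By \eqref{eq:run}, each end of an unfunded arc $e$ lies in a maximal run of weight $\Omega(\delta w(e))$. Contract the maximal runs, choose a rooted spanning forest of the unfunded arcs, and add its edges to $\Lambda$. Charging each to its child run shows that they have length $O(\mu(U)/\delta)$. Now $\length(\Lambda)=O(\delta W)$, and $\Lambda$ connects the two ends of every unfunded arc.

Next scan the inner arcs of each path and divide them into \emph{blocks}. A block is closed as soon as its funded arcs make up at least a fraction $\delta$ of its $w$-weight. Keep the last arc of each closed block. Replace its earlier arcs, if any, by a single arc, and add the funded ones among them to $\Lambda$. If the last block of a path is not closed, replace it together with the final arc of the path by a single arc to $a'_c$, and again add its funded arcs to $\Lambda$. In each block the added arcs make up less than a fraction $\delta$ of the $w$-weight, so $\length(\Lambda)$ is still $O(\delta W)$. The two ends of each removed inner arc are connected in $\Lambda$, so all customers of color $c$ are still connected to the hubs. Discard the components that contain no hub.

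A closed block of $w$-weight $\omega$ leaves at most two arcs in $E$. Give them the radius $r_e=3\omega/\delta$. Let $\pi_e(y)$ be proportional to the amount that the funded arcs of the block drew from $y$. Such a $y$ has weight at most $\omega$ and is within distance $\omega+\omega/\delta$ of every vertex of the block. This is the first condition of Definition~\ref{def:supported}. The funded arcs drew at least $\delta\omega$ in total, so $r_e\pi_e(y)$ is at most $3\delta^{-2}$ times the amount they drew from $y$. Summing gives $\sum_er_e\pi_e(y)\le6\delta^{-4}\mu(y)$, the second condition.

Finally, $G$ consists of $E$, of original arcs and of edges of $H$. This gives the bounds on the degrees and on $w(G)$.
\end{proof}

\subsection{Patching}

The plan will certify connectivity with few edges of $G$ per cell. The other arcs of $E$ will be paid for through the norm in \eqref{eq:local}.

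Initially every edge of $G$ is \emph{active}. Process the sides $s=1,2,\dots,\Delta$ in this order, and call an edge \emph{short} at side $s$ if $w(e)\le s$. Suppose that two distinct cells $Q,Q'$ of side $s$ are joined by $N>\delta^{-d}$ active short edges. Then connect their ends in $Q$ by a path of \emph{patch links}, do the same in $Q'$, and deactivate all these edges except the first in some fixed order. The active edges and the patch links still form a connected graph.

\begin{claim}\label{cl:patch}
The expected length of the patch links is $O(\delta W)$.
\end{claim}

\begin{proof}
Any $N$ points in a cube of side $s$ lie on a path of length $O(sN^{1-1/d})$~\cite{few}. So a patch costs $O(\delta s)$ for each edge that it deactivates. For an edge between customers $x,x'$ let
\[
K_s=s\,\big\|\lfloor(x+\xi)/s\rfloor-\lfloor(x'+\xi)/s\rfloor\big\|_1 .
\]
Reveal the bits of $\xi$ from the least significant upward. For integers $i,i'$ and a fair bit $\zeta$, the mean of $|\lfloor(i+\zeta)/2\rfloor-\lfloor(i'+\zeta)/2\rfloor|$ is $|i-i'|/2$. Hence $K_1,K_2,\dots,K_\Delta$ is a nonnegative martingale with $K_1=\|x-x'\|_1$. Whether the edge is deactivated at side $s$ depends only on $\xi\bmod s$, and in that event $K_s\ge s$. By optional stopping, the expected charge to the edge is $O(\delta\|x-x'\|_1)$.
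\end{proof}

\subsection{Constructing the plan}

Let $\hat\rho_Q$ be a member of $\mathcal L_Q$ nearest to $\rho_Q$. Theorem~\ref{thm:lists} and the choice of $b_0$ give $\Ex\sum_Q\err(Q)=O(\delta W)$.

\smallskip\noindent
{\bf Ports.} Call $y\in X_Q$ \emph{exposed} in $Q$ if it is an end of an edge that is cut by $Q$ and is still active after the sides up to $s_Q$ have been processed. If some such edge is short at side $s_Q$, let $p_Q(y)$ be the point of $\Gamma_Q$ nearest to $y$. Otherwise let $p_Q(y)$ be the nearest point of the subgrid of spacing $\delta s_Q$. The ports of $Q$ are the points $p_Q(y)$. A short cut edge leads to an adjacent cell, so there are at most $3^d\delta^{-d}+(1+1/\delta)^d\le(4/\delta)^d$ ports. Define the total displacement
\[
\Phi=\sum_Q\ \sum_{y\text{ exposed in }Q}\|y-p_Q(y)\|+\sum_{y\in X}\|y-z_{Q(y)}\| .
\]
At the sides $s<w(e)$, an edge $e$ accounts for $\sum_sO(\delta s)=O(\delta w(e))$. The short edges are covered by \eqref{eq:cut}, and the last sum is $O(\mu(X))$. Hence $\Ex\,\Phi=O(\delta W)$.

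\smallskip\noindent
{\bf Arcs.} The \emph{home} of an edge of $G$ is the smallest cell that it is inside, or $\top$ if it has a hub as an end. The home of a patch link is the cell in which it was made. At a node $Q$, represent a customer $y$ exposed in a child $Q'$ by $p_{Q'}(y)$, a customer attached to $Q$ by $z_Q$, and a hub by itself. The following points all have representatives: the ends of active edges with home $Q$, the ends of patch links with home $Q$, and the customers exposed in $Q$. Put into $\mathcal A_Q$
\begin{itemize}
\item for each active arc of $E$ with home $Q$, the arc between the representatives of its ends;
\item for each active link and each patch link with home $Q$, two opposite arcs between the representatives of its ends;
\item for each $y$ exposed in $Q$, two opposite arcs between its representative and $p_Q(y)$.
\end{itemize}
Keep one copy of each arc of the first kind and one copy of each opposite pair.

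Let $G_Q$ consist of the vertices of $G$ in $X_Q$, with the active edges and patch links whose home is in the subtree of $Q$. By induction on the tree, points that have representatives at $Q$ and lie in one component of $G_Q$ have connected representatives, in the sense of Definition~\ref{def:plan}. Hence exposed customers in one component have their ports in one class. Every component of $G_Q$ contains an exposed customer, because the whole graph is connected and the hubs are outside $X_Q$. This gives the connectivity requirement at $Q$. At $\top$ it holds because each customer exposed in the root has an arc to or from a hub.

\smallskip\noindent
{\bf Cost.} Put $\rho_\top=\imb(E)=\hat\rho_\top$. At every node, the arcs of $E$ with home $Q$ have imbalance $\rho_Q-\sum_{Q'}\rho_{Q'}$. Some of them appear in $\mathcal A_Q$ with displaced ends. By the triangle inequality, the norm in \eqref{eq:local} is at most the length of the others, plus these displacements, plus the errors of $Q$ and its children. Degrees are bounded, so each term of $\Phi$ is used $O(1)$ times here and in $\length(\mathcal A_Q)$. The cost of this color is therefore at most
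\[
\length(E)+2\,\length(\Lambda)+2\,\length(\text{patch links})+O(\Phi)+2\sum_Q\err(Q).
\]
The first term is at most the length of the paths of color $c$ in $S$. Each of the others has expectation $O(\delta W)$. This proves Theorem~\ref{thm:structure}. \qed

\section{Proof of Theorem~\ref{thm:lists}}\label{sec:lists}

Fix a supported $E$. For an inner arc $e=(x,x')$ write $\vec e=x'-x$. Give the other arcs the radius $r_e=4\Delta$, which exceeds the side of every cell. The second condition of Definition~\ref{def:supported} yields
\begin{equation}\label{eq:radii}
\sum_{e\text{ inner}}r_e\le M\mu(X),\qquad w(E)\le\sum_{e\in E}r_e\le M\mu(X)+8m_c\Delta .
\end{equation}

\subsection{Velocities}

For a power of two $h\le2\Delta$ and $y\in X$ let
\[
g_h(y)=\frac1{\mu(y)}\sum_{e:\,r_e\le h}\pi_e(y)\,\vec e .
\]
This is zero if $h<\mu(y)$. Also $\sum_h\|g_h(y)-g_{h/2}(y)\|\le M$, and so $\|g_h(y)\|\le M$. The \emph{velocity} $v_R$ of a cell $R$ of side $h$ is the $\mu$-weighted mean of $g_h$ on $X_R$. Put $v_h(y)=v_R$ for $y\in X_R$, and $v_h(y)=0$ if $h<\mu(y)$. Define
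\[
D_h(y)=v_{h/2}(y)-v_h(y),\qquad
\sigma_h(y)^2=\Ex\|D_h(y)\|^2+\|g_h(y)-g_{h/2}(y)\|^2 .
\]
Both vanish if $h<\mu(y)$. Otherwise $D_h(y)$ is determined by $\xi\bmod h$, while $g_h$ and $\sigma_h\geq0$ are not random.

\begin{lemma}\label{lem:energy}
$\sum_y\mu(y)\sum_h\sigma_h(y)^2\le3M^2\mu(X)$.
\end{lemma}

\begin{proof}
For a cell $R$ of side $h$ with children $R'$, let
\[
J_R=\mu(X_R)v_R-\sum_{R'}\mu(X_{R'})v_{R'}=\sum_{y\in X_R}\mu(y)\big(g_h(y)-g_{h/2}(y)\big).
\]
Then $\sum_R\|J_R\|\le M\mu(X)$. Expanding the square gives
\[
\sum_{y\in X_R}\mu(y)\|D_h(y)\|^2=\sum_{R'}\mu(X_{R'})\|v_{R'}\|^2-\mu(X_R)\|v_R\|^2+2\,v_R\cdot J_R .
\]
Sum over all cells. The first two terms telescope to a nonpositive number, and the last contributes at most $2M^2\mu(X)$. The increments of $g$ contribute at most $M^2\mu(X)$.
\end{proof}

\subsection{Predicting the imbalance}

Let $Q$ be a cell of side $s$. For $i\ge0$ let $h_i=2^{-i}s$, and let $\Gamma_i$ be the grid of spacing $h_i$ in the closure of $Q$. For $z\in\Gamma_i$ let
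\[
\psi_{i,z}(x)=\prod_{j=1}^d\max\big(0,\,1-|x_j-z_j|/h_i\big).
\]
These functions sum to $1$ on $Q$. On each cube of side $h_i$ only $2^d$ of them are nonzero. There they are multilinear, with first derivatives $O(1/h_i)$ and second derivatives $O(1/h_i^2)$. By $\nabla\psi_{i,z}(y)$ we mean the gradient of the polynomial on the half-open cube that contains $y$. We describe $\rho_Q$ by the vectors
\[
T_i=\big(\rho_Q(\psi_{i,z})\big)_{z\in\Gamma_i}.
\]

Let $Y_i$ be the union of the sets $X_R$ over the cells $R\subseteq Q$ of side $h_i$ that touch $\partial Q$. Thus $X_Q=Y_0\supseteq Y_1\supseteq\cdots$. For a vector field $F$ on $Y_i$ define the \emph{prediction} $P_i(F)\in\R^{\Gamma_i}$ by
\[
P_i(F)_z=\sum_{y\in Y_i}\mu(y)\,F(y)\cdot\nabla\psi_{i,z}(y)\ \text{ if }z\in\partial Q,\qquad P_i(F)_z=0\ \text{ otherwise}.
\]
The linear map $P_i$ does not depend on $E$, and
\begin{equation}\label{eq:P}
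h_i\|P_i(F)\|_1=O\Big(\sum_{y\in Y_i}\mu(y)\|F(y)\|\Big).
\end{equation}
The next two claims compare $T_i$ with $P_i(g_{h_i})$, and $P_i(g_{h_i})$ with $P_i(v_{h_i})$.

\begin{claim}\label{cl:linear}
For every $i\ge0$ we have $\displaystyle\Ex\sum_Qh_i\|T_i-P_i(g_{h_i})\|_1=O\Big((i+1)2^{-i}\sum_{e\in E}r_e\Big)$, where $Q$ ranges over all cells.
\end{claim}

\begin{proof}
Fix a side $s$ and write $h=h_i$. We show that an arc $e$ of radius $r$ contributes
\begin{equation}\label{eq:arc}
O\big(\min(h,r)\min(1,r/s)\big)
\end{equation}
in expectation to the cells of side $s$. Summing \eqref{eq:arc} over the ranges $s\le r$, $r<s\le2^ir$ and $s>2^ir$ gives $O((i+1)2^{-i}r)$, which proves the claim.

\emph{Coordinates $z\notin\partial Q$.} Here the prediction is zero. Every customer has equal in-degree and out-degree, so $\rho_Q$ is a signed sum of unit masses, one for each arc cut by $Q$, placed at its end $x\in X_Q$. Such a mass contributes at most
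\[
h\sum_{z\notin\partial Q}\psi_{i,z}(x)\le\min\big(h,\mathrm{dist}(x,\partial Q)\big).
\]
If $r>s$, this is within \eqref{eq:arc}. If $r\le s$, the other end lies outside the cube $Q$. Then $\mathrm{dist}(x,\partial Q)\le r$, an event of probability $O(r/s)$.

\emph{Coordinates $z\in\partial Q$.} An inner arc $e=(x,x')$ adds $\psi_{i,z}(x')-\psi_{i,z}(x)$ to $(T_i)_z$ if it is inside $Q$. It adds $\sum_{y\in Q}\pi_e(y)\,\vec e\cdot\nabla\psi_{i,z}(y)$ to $P_i(g_h)_z$ if $r\le h$.

If $r>h$, the arc contributes at most $2h$, and only if one of its ends is within distance $h<r$ of an $s$-wall. This gives \eqref{eq:arc}.

Let $r\le h$. Both ends of $e$ have weight at most $h$, and the ball of radius $r$ around $x$ contains $x'$ and the support of $\pi_e$. If this ball meets no $h$-wall, then by the bound on second derivatives the two terms differ by $O(r^2/h^2)$, and the arc contributes $O(r^2/h)$. Otherwise it contributes $O(r)$, by the bound on first derivatives. The second case has probability $O(r/h)$ and is determined by $\xi\bmod h$. In both cases the contribution is zero unless $x$ is within distance $2h$ of an $s$-wall. By \eqref{eq:wall} this has probability $O(h/s)$ given $\xi\bmod h$. So the expectation is $O(r^2/s)$, as in \eqref{eq:arc}.
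\end{proof}

\begin{claim}\label{cl:average}
Let $\gamma_h=g_h-g_{h/2}+D_h$. For every cell $Q$ and every $i$,
\[
h_i\|P_i(g_{h_i}-v_{h_i})\|_1=O\Big(\sum_{y\in Y_i}\mu(y)\sum_{j\ge i}2^{i-j}\|\gamma_{h_j}(y)\|\Big).
\]
\end{claim}

\begin{proof}
We have $g_{h_i}-v_{h_i}=\sum_{j\ge i}\gamma_{h_j}$. The field $\gamma_{h_j}$ vanishes on customers of weight greater than $h_j$. For each cell $R$ of side $h_j$, its $\mu$-weighted sum over $X_R$ is $J_R-J_R=0$. So on $X_R$ we may subtract a constant from $\nabla\psi_{i,z}$, and what remains has size $O(h_j/h_i^2)$.
\end{proof}

\subsection{The lists}

We round vectors by the following standard lemma, proved in Appendix~\ref{app:tools}.

\begin{lemma}\label{lem:net}
Consider a weighted $\ell_1$ norm on $\R^N$, and let $0<\theta\le1$ and $0<\eta\le\eta'$. There is an explicit set of $O(\log(2\eta'/\eta))\,(6e/\theta)^N$ vectors, including $0$, such that every $F$ with $\|F\|\le\eta'$ is within distance $\theta\|F\|+\eta$ of one of them.
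\end{lemma}

We call this rounding \emph{with precision $\theta$}. For $\theta=1$ we simply round to $0$, so that there is only one outcome. Write $b=b_Q$, so that $\Gamma_Q=\Gamma_{2b}$, and put
\[
\theta_i=\min(1,4^{i-b}),\qquad\theta'_i=\min(1,4^{i-b_0})\ge\theta_i,\qquad\eta=8^{-b}\mu(X_Q).
\]
For each $0\le i\le2b$ we round the following vectors.
\begin{enumerate}
\item The velocity increment $F_i$ on $Y_i$, where $F_0=v_{h_0}$ and $F_i=D_{h_{i-1}}$ for $i\ge1$. It is constant on $X_R$ for each cell $R$ of side $h_i$, so it has $O(2^{(d-1)i})$ coordinates. We round it to $\hat F_i$ with precision $\theta_i$ in the norm
\[
\|F\|_{(i)}=\sum_{j=i}^{2b}\ \sum_{y\in Y_j}\mu(y)\|F(y)\|_1 .
\]
\item The residual $C_i=h_i(T_i-P_i(v_{h_i}))$, in the $\ell_1$ norm. We round its $O(2^{(d-1)i})$ coordinates on $\partial Q$ with precision $\theta_i$, and its $O(2^{di})$ other coordinates with precision $\theta'_i$. The result is $\hat C_i$.
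\end{enumerate}
Since $v_{h_i}=F_0+\dots+F_i$ on $Y_i$, we estimate $T_i$ by
\[
\hat T_i=P_i(\hat F_0+\dots+\hat F_i)+\hat C_i/h_i .
\]
For a function $\phi$ let $\phi_i=\sum_{z\in\Gamma_i}\phi(z)\psi_{i,z}$, and let $\phi_{-1}$ be the constant $\phi(z_Q)$. Define
\begin{equation}\label{eq:decode}
\hat\rho(\phi)=\sum_{i=0}^{2b}\ \sum_{z\in\Gamma_i}\big(\phi(z)-\phi_{i-1}(z)\big)(\hat T_i)_z .
\end{equation}
This is linear in $\phi$, depends only on the values of $\phi$ on $\Gamma_Q$, and vanishes on constants. So $\hat\rho$ is a signed measure on $\Gamma_Q$ of total mass zero. The list $\mathcal L_Q$ consists of the measures $\hat\rho$ for all possible outcomes $(\hat F_i,\hat C_i)_i$ of the rounding. It does not depend on $E$.

\smallskip\noindent
{\bf Size.} We have $s\|\rho_Q\|_1\le s|X_Q|\le2^{\ell_Q}\mu(X_Q)$. With \eqref{eq:P}, this shows that all the rounded vectors have norm at most $\eta'=O(M2^{\ell_Q+b}\mu(X_Q))$. As $\ell_Q\le4^b$, the factors $O(\log(2\eta'/\eta))$ multiply to $\exp(O_\epsilon(b^2))$. Hence
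\[
\log|\mathcal L_Q|\le O_\epsilon(b^2)+\sum_{i<b}O\big(2^{(d-1)i}(b-i)\big)+\sum_{i<b_0}O\big(2^{di}(b_0-i)\big)=O_\epsilon(2^{(d-1)b}).
\]
To evaluate the norms and the maps $P_i$ we need, for every cell $R$, the weight $\mu(X_R)$ and the sums $\sum_{y\in X_R}\mu(y)\nabla\psi(y)$ for the $2^d$ functions $\psi$ that belong to its corners. These are computed beforehand in time $O_\epsilon(n\log n)$. Each member of $\mathcal L_Q$ then takes time $2^{O(b)}$.

\subsection{The error}

Let $\phi$ be $1$-Lipschitz. Then $|\phi-\phi_{i-1}|=O(h_i)$ on the closure of $Q$. The function $\phi_{i-1}$ is continuous and is multilinear on each cube of side $h_i$, so $\phi_i-\phi_{i-1}=\sum_{z\in\Gamma_i}(\phi(z)-\phi_{i-1}(z))\psi_{i,z}$. Thus \eqref{eq:decode}, with $T_i$ in place of $\hat T_i$, equals $\rho_Q(\phi_{2b})$. Since $\|\rho_Q\|_1\le\cut_E(Q)$, duality gives
\[
\err(Q)=O\Big(4^{-b}s\,\cut_E(Q)+\sum_{i=0}^{2b}h_i\|T_i-\hat T_i\|_1\Big).
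\]
By \eqref{eq:P}, the last sum is $O(\sum_i\|F_i-\hat F_i\|_{(i)}+\sum_i\|C_i-\hat C_i\|_1)$. Split $C_i$ into $h_i(T_i-P_i(g_{h_i}))$ and $h_iP_i(g_{h_i}-v_{h_i})$, and note that the second part is supported on $\partial Q$. Up to a factor $O(1)$, therefore, $\err(Q)$ is at most the sum of
\begin{align}
&4^{-b}\big(s\,\cut_E(Q)+\mu(X_Q)+\|F_0\|_{(0)}\big),\label{eq:e1}\\
&\textstyle\sum_{i}\theta'_i\,h_i\|T_i-P_i(g_{h_i})\|_1,\label{eq:e2}\\
&\textstyle\sum_{i}\theta_i\,h_i\|P_i(g_{h_i}-v_{h_i})\|_1+\sum_{i\ge1}\theta_i\|F_i\|_{(i)} .\label{eq:e3}
\end{align}
The term $4^{-b}\mu(X_Q)$ absorbs the $O(b)$ additive errors $\eta$. We now sum each line over all cells and take expectations.

Fix a customer $y$ and $\ell\ge0$, and let $Q$ be the cell of side $s=2^\ell\mu(y)$ that contains $y$. If $y\in Y_j$, then $h_j\ge1$ and $y$ is within distance $h_j$ of an $s$-wall. So \eqref{eq:wall} gives
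\begin{equation}\label{eq:Y}
\Pr[\,y\in Y_j\mid\xi\bmod h_j\,]=O(2^{-j}).
\end{equation}

\smallskip\noindent
{\bf The terms \eqref{eq:e1}.} By \eqref{eq:Y}, the pair $(y,\ell)$ contributes $O(4^{-b(\ell)}M\mu(y))$ in expectation to the last two terms. By \eqref{eq:b}, \eqref{eq:cut} and \eqref{eq:radii}, the expected total is $O(4^{-b_0}(M\mu(X)+m_c\Delta))$.

\smallskip\noindent
{\bf The terms \eqref{eq:e2}.} We have $\sum_i\theta'_i(i+1)2^{-i}=O(b_02^{-b_0})$. By Claim~\ref{cl:linear} and \eqref{eq:radii}, the expected total is $O(b_02^{-b_0}(M\mu(X)+m_c\Delta))$.

\smallskip\noindent
{\bf The terms \eqref{eq:e3}.} Again we follow one pair $(y,\ell)$. For every shift, $\theta_i\le\bar\theta_i:=\min(1,4^{i-b(\ell)})$.

In Claim~\ref{cl:average}, the vector $\gamma_{h_j}(y)$ with $j\ge i$ is determined by $\xi\bmod h_i$, and $\Ex\|\gamma_{h_j}(y)\|\le2\sigma_{h_j}(y)$. By \eqref{eq:Y}, the expected contribution of the pair to the first sum is
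\begin{equation}\label{eq:pair}
O\Big(\mu(y)\sum_{j\ge0}2^{-j}\sigma_{h_j}(y)\sum_{i\le j}\bar\theta_i\Big).
\end{equation}

For the second sum let $j\ge i\ge1$ and $h_j\geq1$. The event $y\in Y_j$ implies two others. The first is that $y$ is within distance $h_j$ of an $h_{i-1}$-wall. It has probability $O(2^{i-j})$ and, like $F_i(y)$, is determined by $\xi\bmod h_{i-1}$. The second is that $y$ is within distance $h_{i-1}$ of an $s$-wall. It has probability $O(2^{-i})$ given $\xi\bmod h_{i-1}$. By the Cauchy--Schwarz inequality,
\[
\Ex\big[\|D_{h_{i-1}}(y)\|\cdot[y\in Y_j]\big]=O\big(2^{-i}\,2^{(i-j)/2}\,\sigma_{h_{i-1}}(y)\big).
\]
Sum over $j\geq i$ and use $\bar\theta_i\le4\bar\theta_{i-1}$. This shows that the contribution to the second sum is also bounded by \eqref{eq:pair}.

Put $\kappa_{\ell,j}=2^{-|j-b(\ell)|/2}$. The sum $\sum_{i\le j}\bar\theta_i$ is $O(4^{j-b(\ell)})$ for $j\le b(\ell)$, and $O(1+j-b(\ell))$ otherwise. In both cases $2^{-j}\sum_{i\le j}\bar\theta_i=O(2^{-b(\ell)}\kappa_{\ell,j})$. Recall that $h_j=2^{\ell-j}\mu(y)$. The sum of \eqref{eq:pair} over $\ell$ is thus $O(\mu(y))$ times
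\[
\sum_{\ell,j}2^{-b(\ell)}\kappa_{\ell,j}\,\sigma_{2^{\ell-j}\mu(y)}(y)
\le\Big(\sum_{\ell,j}4^{-b(\ell)}\kappa_{\ell,j}\Big)^{1/2}
\Big(\sum_{\ell,j}\kappa_{\ell,j}\,\sigma_{2^{\ell-j}\mu(y)}(y)^2\Big)^{1/2}.
\]
The first factor is $O(2^{-b_0})$ by \eqref{eq:b}. If $\ell-j$ is held fixed, then by \eqref{eq:b} the number $j-b(\ell)$ grows by at least $1/2$ each time $\ell$ grows by one. So each $\sigma_h(y)^2$ has total coefficient $O(1)$ in the second factor. By Cauchy--Schwarz over $y$ and Lemma~\ref{lem:energy}, the expected total of \eqref{eq:e3} is
\[
O(2^{-b_0})\sum_y\mu(y)\Big(\sum_h\sigma_h(y)^2\Big)^{1/2}=O(2^{-b_0}M\mu(X)).
\]
The three totals together prove Theorem~\ref{thm:lists}. \qed

\section{Derandomization}\label{sec:derand}

The algorithm makes three random choices. The offset $\beta$ produces at most $n+1$ different partitions into rings. In a ring, the grid of side $\epsilon$ produces at most $(n+1)^d$ different partitions into zones, and nothing else depends on that grid. The shift $\xi$ takes $\Delta^d=O_\epsilon(n^d)$ values. For each partition into rings, we try all the zones and shifts in each ring separately and keep the shortest solution for that ring. The best result is no longer than the expectation in Theorem~\ref{thm:main}, and the time grows by a factor $O_\epsilon(n^{2d+1})$.

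\appendix

\section{Covers}\label{app:covers}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $x,x'$ be consecutive customers of an optimal tour, with $\|x\|\le\|x'\|$. They fall in different rings with probability at most $\epsilon\ln(\|x'\|/\|x\|)\le\epsilon\|x-x'\|/\|x\|$. In that case return to the depot between them, at an extra cost of at most $2\|x\|$. Now each tour serves a single ring, and the expected increase is at most $2\epsilon\,\opt$.

Consider one ring, in its own scale, and let $L$ be the length of its tours. There are at most $L/2$ of them. Divide each tour into \emph{pieces}, the maximal runs of customers in one zone. The number $p$ of pieces has expectation at most $L/2+\sqrt d\,L/\epsilon$. Return to the depot after every $t$ pieces of a tour. This costs at most $2Ap/t\le2\epsilon^2p$. Before each piece visit the hub of its first customer, and after it the hub of its last. This costs $O(\epsilon^2p)$. So the expected increase is $O(\epsilon L)$.

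Every tour now has a type and serves at most $k$ customers, and there are at most $n$ tours. Raise the number of tours of each type to the next member of $\mathcal N$, by adding tours that visit only the hubs. These are no longer than any tour of the same type, so the length grows by a factor of at most $1+\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:assemble}]
A \emph{move} takes a run of consecutive customers from one path and appends it to the customers of another path of the same zone. It creates at most three new edges, each of length $O(\epsilon)$. Let $m=\sum_\tau m_\tau\le\cost(S)$. It suffices to reach a feasible solution with $O(m)$ moves.

\emph{Balancing the types.} View the colors with $n_c>0$ as the edges of a bipartite multigraph between types and zones, and view $f$ as a flow on it. Take a spanning forest of maximum weight for the weights $n_c$. Reroute the flow of each other edge $c$ along the forest path between its ends. All edges on this path have weight at least $n_c$. So the new flow satisfies \eqref{eq:adm}, lives on the forest, and has $|f_c|\le q\delta n_c$. No zone has degree one in its support, and at most $m$ types occur in it. Hence the support has at most $2m$ edges.

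From each color with $f_c<0$ remove $|f_c|$ customers, emptying its fullest paths first. They form at most $\lceil q\delta m_c\rceil$ runs. Hand them to the colors with $f_c>0$ in the same zone, cutting at most one more run for each receiving color. This takes at most $4m+q\delta tm\le5m$ moves. Now each type $\tau$ has total load at most $km_\tau$.

\emph{Forming the tours of one type.} Suppose that $m'$ paths of each color remain, with total load at most $km'$. If the fullest paths, one per color, have total load at most $k$, chain them into a tour. They carry at least a fraction $1/m'$ of the load, so at most $k(m'-1)$ remains.

Otherwise select the emptiest path of each color. These have total load at most $k$. Exchange them for the fullest paths one color at a time, and stop just before the total exceeds $k$. In the color where we stop, move a run from the fullest path to the selected path so that the total is exactly $k$. Chain the selected paths into a tour. Again at most $k(m'-1)$ remains.

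This takes at most one move per tour. With priority queues for the paths of each color, the whole procedure takes time $O_\epsilon(n\log n)$.
\end{proof}

\section{Technical Tools}\label{app:tools}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
(a) We have $\mu(y)\ge\delta\Delta/n\ge1$. From $H_j(y)=O(2^j\Delta)$ we get $\mu(y)=O(\delta\Delta)$, which is at most $\Delta$. From $\sum_yH_j(y)\le2^{j+1}\length(H)$ we get $\mu(X)\le2\delta(\Delta+4\,\length(H))=O(\delta W)$.

(b) Suppose that $y'$ is fewer than $2^i$ steps from $y$ on $H$. Then $H_j(y')\le H_{i+j}(y)$ for all $j$, and $\|y-y'\|\le H_i(y)$. Therefore
\begin{equation}\label{eq:slow}
\mu(y')\le4^i\mu(y),\qquad\|y-y'\|\le4^i\mu(y)/\delta .
\end{equation}
For neighbors take $i=1$ in the first inequality, and use $\|y-y'\|\le H_0(y)\le\mu(y)/\delta$.

(c) Every cell of height $\ell$ is the cube of side $2^\ell\mu(y)$ that contains some customer $y$. Let $i=\lfloor\ell/2\rfloor$, and divide $H$ into $\lceil n2^{-i}\rceil$ runs of at most $2^i$ customers. By \eqref{eq:slow}, the weights in one run take at most $2i+1$ values. Also by \eqref{eq:slow}, the customers of the run with a given weight $\lambda$ meet $O(\delta^{-d})$ cubes of side $2^\ell\lambda$. Finally $2^\ell\le2\Delta=O_\epsilon(n)$, so $\lceil n2^{-i}\rceil=O_\epsilon(n2^{-\ell/2})$.
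\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Rescale the coordinates so that all weights are $1$. If $\|F\|\le\eta$, round $F$ to $0$. Otherwise choose $\lambda=2^j\eta$ with $\lambda/2<\|F\|\le\lambda$, and round each coordinate toward zero to a multiple of $\theta\lambda/2N$. The error is at most $\theta\lambda/2\le\theta\|F\|$. The outcome is described by $j$ and by an integer vector of $\ell_1$ norm at most $2N/\theta$. There are at most $2^N\binom{\lfloor2N/\theta\rfloor+N}{N}\le(6e/\theta)^N$ such vectors.
\end{proof}

\end{document}
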